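# The limits of sparsification: graph homomorphisms and CSP non-redundancy

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove three theorems about sparsifying instances with n variables.

1. For every loopless non-bipartite graph H, H-Coloring has no compression of size O(n^{2−ε}) unless NP ⊆ coNP/poly. This answers the question of Chen, Jansen, Okrasa, Pieterse and Rzążewski.
2. Under the same assumption, no NP-hard Boolean CSP can be compressed polynomially below its non-redundancy. This is tight for oracle communication protocols.
3. Non-redundancy cannot always be attained by efficiently deleting redundant constraints, assuming that random 3-SAT is hard to refute below n^{3/2} clauses. In particular, the sparsification theorem of Brakensiek and Guruswami cannot be made algorithmic.

## 1. Background and results

A *compression* is a polynomial-time reduction of a problem to any other problem. Its size is the output length as a function of the number n of variables or vertices.

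Our lower bounds hold in the stronger model of Dell and van Melkebeek [DvM]. In an *oracle protocol*, polynomial-time Alice holds the input and talks to an unbounded Bob, who has no input. The *cost* is the number of bits Alice sends. We allow zero-error randomization: Alice never errs, but may give up with probability at most 1/2. A compression gives a protocol whose cost is its size.

### Graph homomorphisms

H-Coloring asks whether the input graph has a homomorphism to a fixed graph H. It is in P if H is bipartite or has a loop, and NP-complete otherwise [HN].

Subquadratic compression was ruled out for cliques by Jansen and Pieterse [JP]. Chen et al. [CJOPR] ruled it out for all NP-hard cases of *List* H-Coloring and asked about the problem without lists. The best previous answer, by Berkman and Haviv [BH], covers projective cores. We settle every case.

**Theorem 1.** Let H be loopless and non-bipartite, and let ε > 0. Unless NP ⊆ coNP/poly, H-Coloring has no oracle protocol of cost O(n^{2−ε}), and hence no compression of that size.

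### Non-redundancy as a lower bound

A *language* Γ is a finite set of relations on a finite domain. A constraint in an instance of CSP(Γ) is *essential* if some assignment, called its *witness*, violates it and no other constraint. An instance is *non-redundant* if all its constraints are essential. The largest number of constraints in such an instance on n variables is NRD_Γ(n) [BCK].

Kernel lower bounds matching non-redundancy were known in special cases. These include k-SAT [DvM], Boolean languages of arity at most three [CJP], certain coloring languages [Hav], and a family with rational exponents [BGJLW]. Both [BGJLW] and [Hav] highlight this agreement, and [Hav] asks for the precise relationship. We prove a general theorem.

Call Γ a *projective core* if its domain has at least two elements, its unary polymorphisms are bijections, and its idempotent polymorphisms are projections. By Post's classification, this includes every Boolean language on the NP-hard side of Schaefer's dichotomy.

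**Theorem 2.** Let Γ be a projective core, for example any NP-hard Boolean language.

- (a) CSP(Γ) has an oracle protocol of cost O(NRD_Γ(n) log² n).
- (b) Unless NP ⊆ coNP/poly, it has no oracle protocol of cost O(NRD_Γ(n)/n^ε), and hence no compression of that size, for any ε > 0.

### Non-redundancy is not efficiently attainable

Every instance has an equivalent subinstance with at most NRD_Γ(n) constraints, where "equivalent" means having the same solutions. Brakensiek and Guruswami [BG] proved much more. For a relation R, every unweighted instance has a reweighted subinstance of size NRD_R(n)·polylog n that preserves the number of violated constraints of every assignment within a factor 1 ± ε, for fixed ε.

Their proof is non-constructive, and they leave efficient construction open. Carbonnel [Car] asked the related question of whether every CSP can be kernelized to its non-redundancy. This is described as a major open problem in [BGP].

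We use the polynomial-density form of Feige's hypothesis [Fei, DLS].

**Hypothesis R3SAT.** For every fixed γ ∈ (0, 1/2), no randomized polynomial-time algorithm does both of the following on 3-CNF formulas with ν variables and 2⌈ν^{3/2−γ}⌉ clauses:

- accepts each satisfiable formula with probability 1 − o(1);
- rejects a uniformly random formula with probability 1 − o(1).

**Theorem 3.** There are a finite relation R and constants c, δ > 0 such that:

- (a) NRD_R(n) = O(n^c).
- (b) Under R3SAT, no randomized polynomial-time algorithm finds, for every instance of CSP(R) with probability at least 2/3, an equivalent subinstance with O(n^{c+δ}) constraints.

The support of a sparsifier is an equivalent subinstance. So, under R3SAT, the sparsifiers of [BG] cannot be computed efficiently, even with a small polynomial loss. Likewise, Carbonnel's question has a negative answer for kernels that work by deleting redundant constraints. Theorem 3 does not rule out kernels that re-encode the instance arbitrarily. We do not optimize R or δ.

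## 2. Lower bounds from lookups

We use the complementary witness lemma.

**Lemma 4 [DvM].** Let t(s) be a polynomially bounded positive integer function. Suppose the OR of t(s) SAT instances of length at most s has an oracle protocol of cost O(t(s) log t(s)), in which Alice may be co-nondeterministic. Then NP ⊆ coNP/poly.

This covers zero-error protocols, since we can treat giving up as acceptance.

A *lookup circuit* for an array β ∈ {0,1}^m is a Boolean circuit with additional gates that map a binary address j to β(j). An out-of-range address causes rejection.

Say that a problem has *capacity* m(n) if there is a polynomial-time construction with the following behavior.

- Its input is an array of length m(n), a lookup circuit with S wires, and polynomial-length advice depending only on n.
- Its output is an instance with at most S·n·polylog n variables, which is satisfiable if and only if the circuit is.

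**Lemma 5.** Let m(n) = Ω(n) be polynomially bounded, with m(kn) = O(k^r m(n)) for a constant r. Unless NP ⊆ coNP/poly, a CSP of capacity m has no oracle protocol of cost O(m(n)/n^ε).

*Proof.* Given s, put n = s^C for a large constant C, and t = ⌊m(n)/(s+1)⌋. Alice writes her t formulas into an array, padding each to s+1 bits. She builds a lookup circuit that takes an index and an assignment, reads the indexed formula, and evaluates it. The circuit has s^{c₀} polylog n wires, where c₀ is an absolute constant.

Alice sends s, and Bob returns the advice. For large s, she obtains an instance with at most n·s^{c₀+1} variables, and pads it to exactly that number. The assumed protocol then costs O(m(n)·s^{r(c₀+1)−Cε}). This is O(t) when C is large enough, so Lemma 4 applies. ∎

## 3. Proof of Theorem 1

We show that H-Coloring has capacity n².

Replace H by its core. Each component is then a non-bipartite core, and no component maps to another. Fix a component H₀. The graphs we build for H₀ are connected and contain a homomorphic image of H₀, so they map to H if and only if they map to H₀. Hence assume that H is a connected core.

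Write ∼ for adjacency. Powers H^k are categorical, and they are connected because H is connected and non-bipartite. In this section, a *polymorphism* is a homomorphism f: H^k → H with f(x,…,x) = x.

The use of polymorphisms acting on topological invariants follows Taylor [Tay] and Meyer and Opršal [MO]. The new ingredient is Lemma 7.

### 3.1 Selecting a coordinate

Let X be Lovász's neighborhood complex of H. Its simplices are the nonempty vertex sets with a common neighbor. It is connected, since any two vertices are joined by an even walk.

Its Euler characteristic equals

$$\sum_{A,B\ne\emptyset,\ A\times B\subseteq E(H)}(-1)^{|A|+|B|},$$

as one sees by summing over B first. Since H has no loops, swapping A and B pairs up equal terms. The Euler characteristic is therefore even, so X is not rationally acyclic. Let q ≥ 1 be least such that the rational homology group U = H_q(X; ℚ) is nonzero.

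View points of X as probability vectors on V(H). A polymorphism f extends multilinearly to a continuous map f̂: X^k → X. Indeed, if wᵢ is a common neighbor of the support of the i-th argument, then f(w₁,…,w_k) is a common neighbor of the support of the image.

This extension respects projections. It also respects composition up to homotopy. At each point, the composite of the extensions and the extension of the composite are supported in one common neighborhood, so the straight-line homotopy stays in X.

By the Künneth formula and the choice of q, the projections identify H_q(X^k; ℚ) with U^k. Thus f induces a linear map

$$(u_1,\dots,u_k)\mapsto f_1u_1+\dots+f_ku_k,$$

compatibly with composition. Here fᵢ: U → U is induced by the simplicial map that fixes all other arguments of f at arbitrary vertices. Idempotence gives Σfᵢ = I.

**Lemma 6.** There is a nonzero linear functional φ on U with the following property. Every polymorphism f has a coordinate ξ(f) such that φfᵢ = φ for i = ξ(f), and φfᵢ = 0 otherwise. Moreover, if g(x₁,…,x_l) = f(x_{π(1)},…,x_{π(k)}), then ξ(g) = π(ξ(f)).

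*Proof.* Let 𝒜 be the finite set of maps s₁, as s ranges over binary polymorphisms. It contains every fᵢ, by identifying the other arguments. It is closed under A ↦ I − A, by swapping arguments. It is closed under products, by forming s(t(x,y),y).

A nilpotent A ∈ 𝒜 is zero. This is because I − A is unipotent and has finitely many powers, and we are in characteristic zero.

The set Λ of complex eigenvalues of members of 𝒜 is finite and closed under λ ↦ λ² and λ ↦ 1 − λ. Its nonzero elements therefore have modulus 1. Any λ ∈ Λ∖{0,1} satisfies |λ| = |1−λ| = 1, so λ = e^{±iπ/3}. Then λ² ∈ Λ∖{0,1} is not of that form, a contradiction. Hence Λ ⊆ {0,1}.

It follows that A(I−A) ∈ 𝒜 is nilpotent, so A² = A. For A, B ∈ 𝒜, both AB(I−A) and (I−A)BA now square to zero, so they vanish. Thus AB = ABA = BA.

Commuting idempotents have a common left eigenvector φ, with eigenvalues 0 and 1. Since Σfᵢ = I, exactly one fᵢ has eigenvalue 1. The last assertion follows from g_j = Σ_{π(i)=j} fᵢ. ∎

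**Lemma 7.** If s is a binary polymorphism with ξ(s) = 1, then there is a walk a ∼ b ∼ c ∼ d in H with s(a,c) ≁ s(d,b).

*Proof.* Suppose that s(a,c) ∼ s(d,b) for every such walk.

For a bipartite graph B with ordered sides (P,P′), let X(B) consist of the nonempty subsets of P with a common neighbor. A homomorphism h: B → H induces a simplicial map X(B) → X. Call (B,h) *detected* if φh_* ≠ 0 on H_q(X(B); ℚ).

The projection H × K₂ → H is detected. Choose a detected pair with as few vertices as possible. Then B is connected, and it has at least three vertices because q ≥ 1.

Pick an edge cb with c ∈ P, and define

$$h'(v)=s(h(v),h(c))\ \text{ for } v\in P,\qquad h'(v)=s(h(v),h(b))\ \text{ for } v\in P'.$$

This is a homomorphism, and h′_* = s₁h_*. So (B,h′) is detected.

Let B⁺ be B with all edges between N(b) and N(c) added. For a ∈ N(b) and d ∈ N(c), apply our supposition to the walk h(a), h(b), h(c), h(d). It gives h′(a) ∼ h′(d). Thus h′ is a homomorphism on B⁺. The pair (B⁺,h′) is detected because X(B) ⊆ X(B⁺).

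One of b and c has a second neighbor.

- Suppose d ∈ N(c)∖{b}. In B⁺ we have N(b) ⊆ N(d), so deleting b does not change X(B⁺).
- Suppose a ∈ N(b)∖{c}. In B⁺ we have N(c) ⊆ N(a), so every simplex containing c stays a simplex when a is added. Sliding c to a is a deformation retraction onto X(B⁺ − c).

In either case we obtain a smaller detected pair, a contradiction. ∎

### 3.2 Simulating lookup circuits

**Ordinary gates.** We use the standard long-code construction, as in [BBKO]. Start with one *anchor* copy of H. For each wire v, take a copy of H² and identify its diagonal with the anchor.

Each gate, and the requirement that the output be 1, is a nonempty relation T ⊆ {0,1}^k on wires v₁,…,v_k, with k ≤ 3. Take a copy of H^T for it. Identify the vertex (a,c) of wire vᵢ with the tuple whose t-th entry is a if tᵢ = 1, and c otherwise.

A consistent assignment to the wires gives an *honest* coloring. A wire of value 1 uses the first projection, a wire of value 0 uses the second, and each gate projects to its actual tuple.

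Conversely, take any H-coloring. Since H is a core, we may compose with an automorphism so that the coloring is the identity on the anchor. Each wire v then carries a polymorphism s_v. Decode v as 1 if ξ(s_v) = 1, and as 0 otherwise. By Lemma 6, the decoded values satisfy every gate.

**Links.** To *link* two wires v and v′, join (a,c) in v to (d,b) in v′ for every walk a ∼ b ∼ c ∼ d. This adds no vertices. Links have two properties.

- An honest coloring respects the link unless both wires have value 1.
- By Lemma 7, two linked wires that both decode to 1 carry different polymorphisms.

**Lookup gates.** Let K be the number of binary polymorphisms, and assume n > K. Take a prime p ∈ [n,2n], and view the n² addresses as distinct pairs (x,y) ∈ 𝔽_p².

Treat the output of a lookup gate as a free wire. For e ∈ {0,1}, 0 ≤ j ≤ K and i ∈ 𝔽_p, create a wire v(e,j,i). Using n·polylog n ordinary gates, check that the address (x,y) is in range and enforce

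> v(e,j,i) = 1 if and only if the output is e and i = x + jy.

For each e and each address (x′,y′) with β(x′,y′) ≠ e, link all pairs among the K+1 wires v(e, j, x′+jy′).

Suppose the output is correct. Two of the values x + jy determine (x,y), so no two linked wires both have value 1. The honest coloring is therefore valid.

Suppose instead that the decoded output is incorrect. Then K+1 pairwise linked wires decode to 1. Two of them carry the same polymorphism, which is impossible.

The graph is connected, has at most S·n·polylog n vertices, and is H-colorable exactly when the circuit is satisfiable. If the identifications create a loop, output a fixed no-instance instead. Lemma 5 now proves Theorem 1. ∎

## 4. Proof of Theorem 2

Let r be the maximum arity and D the domain. Some relation of Γ is neither empty nor full, so constraints with disjoint scopes give NRD_Γ(n) = Ω(n). Restricting a non-redundant instance on kn variables to a random set of n variables gives NRD_Γ(kn) = O(k^r NRD_Γ(n)).

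### 4.1 Upper bound

This is a sampling argument in the style of Clarkson [Cla]. Alice sends n, and Bob returns m = NRD_Γ(n). Alice keeps a set J, initially containing all her constraints.

In each round she sends 2m independent uniform samples from J. Bob returns all constraints on the n variables that the samples imply; there are O(n^r) of them. Alice removes these from J.

In any list of 2m+1 constraints, the entries not implied by the others form a non-redundant instance, so there are at most m of them. By symmetry, a fresh sample is implied by 2m earlier samples with probability at least 1/2. Each round therefore at least halves the expected size of J.

After O(log n) rounds, J is empty with probability at least 1/2. In that case the samples are equivalent to the input, and Bob decides their satisfiability. Otherwise Alice gives up. The cost is O(m log² n).

### 4.2 Lower bound

We show that CSP(Γ) has capacity m = NRD_Γ(n) − 1.

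Add |D| anchor variables, one per domain element, carrying every constraint that those elements satisfy. Since Γ is a core, every solution can be normalized by an automorphism so that the anchors take their own values.

With these constants available, the only polymorphisms are projections. By Geiger's theorem [Gei], every relation on D is then definable by conjunction, equality and existential quantification. So we can simulate Boolean gates, and read the bits of a variable's value, with O(1) extra variables each.

The advice is a non-redundant instance C₀,…,C_m on n variables. Let σ₀,…,σ_m be its witnesses. The *description* of a constraint is its relation and scope, which take O(log n) bits.

**Lookup by description.** Let β be any array indexed by 1,…,m. Suppose some wires hold the description of C_j, where j ≥ 1. We force a new wire e to equal β(j).

Create two fresh copies X⁰ and X¹ of the n variables. On X^b, impose all Cᵢ with i ≥ 1 and β(i) ≠ b. Add a circuit of size O(n log n) checking that X^e *violates* the described constraint.

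If the check succeeds, then C_j was not imposed on X^e, so e = β(j). Conversely, for e = β(j), assign σ_j to X^e and σ₀ to the other copy. All imposed constraints hold, and the check succeeds.

**Finding the description.** Arrange 1,…,m as a binary tree in which i has children 2i and 2i+1. Each bit of the descriptions of C_{2i} and C_{2i+1} is an array indexed by i, with zeros for missing children. So O(log n) lookups by description turn the description of Cᵢ into those of its children.

Hard-wire the description of C₁. Given an address j, check that it is in range and follow its binary expansion down the tree. Use ⌈log₂ m⌉ rounds, keeping the current description once j is reached. Then look up the desired array entry by description.

Each lookup gate thus uses O(log² n) lookups by description, and n·polylog n variables in total. Lemma 5 completes the proof. ∎

## 5. Proof of Theorem 3

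Our relation will encode parity equations in which some errors are permitted. A packing argument forces the errors to be polynomially sparse. A large non-redundant instance would then give an impossibly good four-query locally decodable code. On the other hand, the permitted errors are flexible enough to encode satisfiable 3-CNF formulas.

### 5.1 Schemes and tables

We first set up a convenient way to design relations. A *scheme* consists of:

- finitely many *attributes*, each with a finite set of values;
- sets F ⊆ Q of vectors that give a value to every attribute;
- an integer d ≥ 1;
- finitely many *size bounds* (π, s_π), where s_π is a positive integer and the attribute sets π together cover all attributes.

A *table* is a set of rows, each giving a *name* to every attribute. Names of different attributes are regarded as distinct. A *valuation* gives each name a value, and so gives each row a value vector.

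A valuation is a *witness* for a row e if every row evaluates into Q and e is the only row that evaluates into F. A table is *irredundant* if every row has a witness. It is *(N,ε)-bounded* if its projection to each π has at most N^{s_π+ε} elements.

**Lemma 8.** Given a scheme, put q = max s_π. There are a relation R and an integer k such that, with α = (d+k)/q, the following hold.

- (a) Suppose that, for some ε > 0 and all large N, every irredundant (N,ε)-bounded table has fewer than N^{d−ε} rows. Then NRD_R(n) = O(n^{α−ε′}) for some ε′ > 0.
- (b) From an (N,0)-bounded table with at most N^d rows, one can build in polynomial time an instance of CSP(R) with Θ(N^q) variables and N^k constraints per row, all distinct. If a row has a witness, then all its constraints are essential.

*Proof.* Put p = q+d and add Boolean attributes h₁,…,h_p. The *positions* are the following sets of attributes:

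- every q-element subset of {h₁,…,h_p};
- the set π ∪ {h₁,…,h_{q−s_π}}, for each size bound.

Let r be the number of positions. The domain of R consists of 0, 1, and the value vectors of all positions.

Consider vectors on all attributes whose original part lies in Q, and lies in F exactly when h_{q+1} = … = h_p = 1. Restricting such a vector to each position gives an r-tuple. Let Q\* be the set of these tuples, and let F\* be the subset in which every hᵢ is 1. Following the padding trick of [BGJLW], define

$$R=(Q^*\times\{0,1\}^r)\setminus(F^*\times\{1^r\}),\qquad k=q+qr.$$

Thus α = p/q + r.

*Proof of (b).* Give the rows distinct tuples of names in [N]^d for h_{q+1},…,h_p. Extend each row by all tuples of names in [N]^q for h₁,…,h_q. Create a variable for each position and each tuple of names occurring there. There are at most N^q variables per position, and each extended row specifies the first half of a constraint.

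For the second half, take r fresh groups of N^q variables and use all choices of one variable per group.

Consider a constraint whose row has a witness. Use that witness on the original names. Set to 1 exactly the h-names and second-half variables of this constraint. This assignment violates the constraint and no other.

*Proof of (a).* Take a non-redundant instance on n variables, fix witnesses, and put N = ⌈n^{1/q}⌉.

Constraints whose own witness sends their first half outside Q\* have distinct first halves. There are at most n^r of them. Likewise, at most n^r constraints have their second half sent outside {0,1}^r.

Group the remaining constraints by their second half. It suffices to show that each group has fewer than N^{p−η} members, for a small constant η > 0. Suppose that some group has at least that many. Within it, each witness sends all first halves into Q\*, and only its own into F\*.

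Turn the group into a table. For each attribute, join two constraints if they have the same variable at a position containing that attribute. Use the connected components as that attribute's names. The witnesses become valuations, and each position has at most n ≤ N^q tuples of names.

A row is determined by its h-names, since its witness sets them all to 1. So we may view rows as points of a p-dimensional grid. Every projection to q coordinates has size at most N^q. By Shearer's inequality, every projection to p−1 coordinates has size at most N^{p−1}.

Repeatedly delete the points of any axis-parallel line containing fewer than N^{1−2η} points. This deletes at most pN^{p−2η} points, so some remain. Every proper prefix of a remaining point now has at least N^{1−2η} possible next names.

Choose names for h₁,…,h_q successively, each uniformly among the possible next names. The rows with this prefix form a *slice* with at least N^{d(1−2η)} rows. Each prefix of length j has probability at most N^{−j(1−2η)}. So the expected number of π-tuples in the slice is at most

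$$N^q\cdot N^{-(q-s_\pi)(1-2\eta)}\le N^{s_\pi+2q\eta}.$$

By Markov's inequality, some slice is (N,3qη)-bounded.

Under the witness of a row in that slice, h₁,…,h_q equal 1 throughout the slice. Hence no other row of the slice evaluates into F. Forgetting the h-attributes therefore gives an irredundant table with the same number of rows. For small η, this contradicts the hypothesis. ∎

### 5.2 The scheme

Write M = N³ and V = N^{30}. Set d = 63, so that N^d = MV².

The attributes are z, τ, u, κ, a, b, y, x₁,…,x₄ and w₁,…,w₄. The size bounds are:

| Attribute set | N^{s_π} |
|---|---|
| {τ} | N |
| {z}, {u} | M |
| each {wᵢ} | V/N |
| each {xᵢ} | V |
| {κ,a}, {κ,b}, {κ,y,z} | V² |

Every attribute's value includes a bit saying whether it is *marked*. In addition:

- each xᵢ carries a *data bit* in 𝔽₂;
- a carries a set A ⊆ [30], and b carries a set B ⊆ [30];
- y carries two sets Y⁺, Y⁻ ⊆ [30].

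The *keys* are

$$\{z,x_1,x_2\},\ \{z,x_3,x_4\},\ \{z,\kappa,u\},\ \{z,\kappa,a\},\ \{z,\kappa,b\},\ \text{and }\{z,\tau,x_i,w_i\}\text{ for } i=1,\dots,4.$$

The set Q is defined by three rules.

- **(Q1)** If all attributes of some key are marked, then all attributes are marked.
- **(Q2)** A ⊆ Y⁺ and B ⊆ Y⁻. If Y⁺ ∩ Y⁻ ≠ ∅, then z is marked.
- **(Q3)** If z is marked and A ∩ B = ∅, then the four data bits sum to 1 if τ is marked, and to 0 otherwise.

The set F consists of the vectors in Q with all attributes marked. Let R be the relation given by Lemma 8.

### 5.3 The non-redundancy is small

**Lemma 9.** For some ε > 0 and all large N, every irredundant (N,ε)-bounded table has fewer than MV²N^{−ε} rows.

*Proof.* Suppose otherwise, and fix a witness for each row. The symbols ≲ and ≳ hide factors N^{O(ε)}, with absolute constants in the exponent.

By (Q1), each key determines the row. Indeed, a second row with the same key names would evaluate into F under the first row's witness.

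**Step 1: pruning.** At most V²M^{−1}N^{−4ε} names of κ occur with more than MN^{5ε} names of a. By the key {z,κ,u}, each lies in at most M²N^{2ε} rows. Delete all those rows, of which there are at most MV²N^{−2ε}.

There remain ≳ MV² rows. There are now ≲ MV² triples of names (κ,a,b) for which both (κ,a) and (κ,b) occur.

**Step 2: errors are sparse.** Call a row f *noisy for e* if z(f) = z(e) and f has A ∩ B ≠ ∅ under the witness of e.

Fix names of x₁ and x₂, and let Φ be the set of rows having them. These rows have distinct z-names. By (Q1):

> (∗) If e ≠ e′ belong to Φ, then the witness of e does not mark z(e′).

Fix a color j ∈ [30]. A *cell* is a nonempty set consisting of all rows with given names (κ,y,z). There are ≲ V² cells. Consider a cell P whose z-name is z(e) for some e ∈ Φ. Let P° be its set of rows with j ∈ A ∩ B under the witness of e. Associate with P the rectangle

$$\{(\kappa(f),a(f),b(f')) : f,f'\in P^\circ\}.$$

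By the keys {z,κ,a} and {z,κ,b}, it has |P°|² elements.

These rectangles are disjoint. Suppose (κ,a,b) belongs to those of distinct cells P and P′, associated with e and e′.

- If e = e′, then both cells contain the unique row with names (z(e),κ,a), which is impossible.
- If e ≠ e′, use the witness of e. It puts j in A at the name a, and in B at the name b. The cell P′ contains a row with a and a row with b. By (Q2), its y-name has j ∈ Y⁺ ∩ Y⁻, so z(e′) is marked. This contradicts (∗).

Step 1 therefore gives Σ_P |P°|² ≲ MV². By Cauchy–Schwarz, Σ_P |P°| ≲ V²√M.

Sum over the 30 colors and the ≲ V² choices of Φ. The average row has ≲ V²/√M = V²N^{−3/2} noisy rows. Call a row *quiet* if it has at most twice the average number. At least half the rows are quiet, so some z-name has a set E₀ of ≳ V² quiet rows.

**Step 3: extracting a code.** Call names of τ *labels*. At least half the rows of E₀ have a label that occurs in ≳ V²/N rows of E₀. There are ≲ V²/N pairs of names (x₁,w₁), so ≳ N of those rows share one such pair.

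By the key {z,τ,x₁,w₁}, these selected rows have distinct labels. Let T be the set of their labels. By (Q1), the witness of each selected row marks its own label and no other label in T.

There are ≳ V² rows of E₀ with labels in T. Delete those that are noisy for any selected row. Since |T| ≲ N, this removes ≲ V²N^{−1/2} rows. For small ε, the remaining set E has |E| ≳ V².

For a name v of any xᵢ, let g(v) ∈ 𝔽₂^T list its data bits under the selected witnesses. By (Q3), every row in the set E_τ ⊆ E of rows with label τ satisfies

$$g(x_1)+g(x_2)+g(x_3)+g(x_4)=\mathbf e_\tau, \tag{1}$$

where **e**_τ is the unit vector. By the keys {z,τ,xᵢ,wᵢ}, each such name v lies in at most Δ ≲ V/N rows of E_τ.

**Step 4: the code cannot exist.** We use the Kikuchi-graph form of the lower bound for locally decodable codes [KdW, AGKM]. See [LDC] for another use of such codes in bounding non-redundancy.

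Let W be the set of all x-names. Add dummy names with g = 0 if needed, so that V ≤ |W| ≲ V. Put ℓ = ⌊N^{1/4}⌋.

Build a bipartite multigraph between two copies of W^ℓ. A τ-edge is specified by a row of E_τ, an ordered pair of distinct coordinates, and a filling of the other ℓ−2 coordinates. Its left endpoint has (x₁,x₂) in the chosen coordinates, and its right endpoint has (x₃,x₄). There are ℓ(ℓ−1)|E_τ||W|^{ℓ−2} such edges.

Fix the row and coordinates, and choose the filling at random. By the key {z,x₁,x₂}, another τ-edge at the left endpoint must use at least one randomly filled coordinate. A given pair of coordinates supports such an edge with probability at most Δ/|W|. The same holds on the right.

So the edge meets another τ-edge with probability at most 2ℓ²Δ/|W| ≲ N^{−1/2}. At least half the τ-edges therefore form a matching. It covers a fraction

$$\rho_\tau\ \ge\ \frac{\ell(\ell-1)|E_\tau|}{2|W|^2}$$

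of the vertices.

Choose a uniformly random vertex, and let Z be the sum of g over its entries. By (1), the two ends of a τ-edge give values of Z that differ exactly in coordinate τ. Conditioning on the matching edge that contains the vertex shows that the entropy of Z_τ, given all other coordinates, is at least ρ_τ. By the chain rule,

$$1+\ell\log_2|W|\ \ge\ \mathrm{Ent}(Z)\ \ge\ \sum_\tau\rho_\tau\ \ge\ \frac{\ell(\ell-1)|E|}{2|W|^2}.$$

Thus |E| ≲ V²N^{−1/4}. For small ε, this contradicts |E| ≳ V². ∎

By Lemmas 8 and 9, NRD_R(n) = O(n^{α−2δ}) for some δ > 0. Setting c = α − 2δ proves Theorem 3(a).

### 5.4 An efficient sparsifier refutes random 3-SAT

Suppose an algorithm finds equivalent subinstances of size O(n^{α−δ}). Run it O(log n) times, discard outputs that are too large or are not subinstances, and take the union. The result always has size O(n^{α−δ} log n), and is equivalent with probability 1 − o(1).

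Fix 0 < γ < min(δ, 1/20). The input formula has ν variables and m = 2⌈ν^{3/2−γ}⌉ clauses. Write (C₁,C₂,C₃) for the variables of a clause C. In a random formula these are independent uniform ordered triples of distinct variables, with independent uniform signs.

Let β_C be the bit such that an assignment σ makes an odd number of literals of C true exactly when

$$\sigma(C_1)+\sigma(C_2)+\sigma(C_3)=\beta_C \pmod 2. \tag{2}$$

Put N = ⌈(2ν)^{1/30}⌉, so that 2ν ≤ V = O(ν). The following algorithm accepts immediately if any of its tests fails.

**Step 1: the Feige–Kim–Ofek test [FKO].** Write the literal values of a clause as λ₁, λ₂, λ₃ ∈ {±1}, with +1 meaning true. On a satisfied clause, the expression

$$\tfrac12\Big(\sum_i\lambda_i-\sum_{i<j}\lambda_i\lambda_j\Big)$$

equals 1 if (2) fails, and 0 otherwise. Its sum over all clauses has the form ⟨l,s⟩ + sᵀLs, where s ∈ {±1}^ν is the assignment and L is symmetric. Test that

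$$\|l\|_1+\nu\|L\|\le \sqrt{m\nu}\,\log^2\nu .$$

If the test passes, every satisfying assignment violates at most √(mν) log² ν of the equations (2).

A random formula passes with probability 1 − o(1). Indeed, E‖l‖₁ = O(√(mν)). Also, L is a sum of m independent mean-zero matrices of bounded norm, each with second moment of norm O(1/ν). The matrix Bernstein inequality [Tro] gives ‖L‖ = O(√((m/ν) log ν)) with high probability.

**Step 2: pairing clauses.** Test that each variable is the first variable of at most 2m/ν clauses. Split the clauses into a left half and a right half. Give each left clause an independent uniform label τ(C) ∈ [N].

A *pair* g = (C,C′) consists of a left and a right clause with C₁ = C′₁. Give it the label τ(C), the variables

$$(v_1,v_2,v_3,v_4)=(C_2,C'_2,C_3,C'_3),$$

and independent uniform names w₁,…,w₄ ∈ [V/N].

Discard every pair that agrees with another pair on (v₁,v₂), on (v₃,v₄), or on some (τ,vᵢ,wᵢ). Let G be the set of remaining pairs. Test that |G| ≥ m²/(5ν). The degree test also gives |G| ≤ m²/ν, so |G| = Θ(V^{2−2γ}).

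For a random formula, Chernoff bounds show that, with high probability, the degree test passes and there are (1+o(1))m²/(4ν) pairs. For a given pair, the expected number of conflicts is:

- O(m²/ν³) from pairs sharing no clause with it;
- O(mN/ν²) from pairs sharing one clause with it.

Both are o(1). So the test on |G| also passes with probability 1 − o(1).

**Step 3: hiding a label.** Choose g\* ∈ G uniformly, and put τ\* = τ(g\*). For left clauses and for pairs g = (C,C′), define modulo 2

$$\beta'_C=\beta_C+[\tau(C)=\tau^*],\qquad \beta(g)=\beta'_C+\beta_{C'}.$$

By Behrend's construction [Beh], we can compute a set S ⊆ [M] of size M^{1−o(1)} with no nontrivial three-term arithmetic progression. Partition G uniformly at random into classes of size |S|, with the last possibly smaller. Let κ(g) be the class of g. Assign elements u(g) ∈ S that are distinct within each class.

Form a table with one row for each (z,g) ∈ [M] × G. Use the names z, τ, κ, u, wᵢ already defined, together with

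$$x_i=v_i\ (i\le3),\quad x_4=(v_4,\beta(g)),\quad a=(\kappa,z+u),\quad b=(\kappa,z-u),\quad y=(\kappa,z).$$

Every key determines the row. For large ν we have 2M(|G|/|S| + 1) ≤ V². So the table is (N,0)-bounded, and it has at most MV² rows.

**Step 4: the decision.** Build the instance of Lemma 8(b) and sparsify it. Accept if and only if all constraints of all rows (z,g\*) are retained.

**Random formulas are rejected.** Ignore the test in Step 1, which changes the acceptance probability by o(1).

The bits β′_C for left clauses and β_{C′} for right clauses are independent and uniform, even given the variable triples, labels, w-names and g\*. So, conditional on the table and the sparsifier's output, g\* is uniform in G.

Since q = 60, we have n = Θ(V²). The instance has M|G|N^k = Ω(n^{α−γ}) constraints, divided equally among the pairs. As γ < δ, the sparsifier retains an o(1) fraction of them. The acceptance probability is therefore o(1).

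**Satisfiable formulas are accepted.** Assume that the tests pass, and fix a satisfying assignment σ.

Give a name v of x₁, x₂ or x₃ the data bit σ(v). Give a name (v,β) of x₄ the data bit σ(v)+β. Call a pair *bad* if either of its clauses violates (2). For every other pair g, adding the two equations (2) shows that its data bits sum to [τ(g) = τ\*].

The fraction of bad pairs in G is at most

$$\frac{\sqrt{m\nu}\,\log^2\nu\cdot 2m/\nu}{m^2/(5\nu)}=O(\nu^{-1/4+\gamma/2}\log^2\nu),$$

which is at most V^{−1/5} for large ν. A given class contains more than 30 bad pairs with probability at most (MV^{−1/5})^{31} = V^{−3.1}. So, with probability 1 − o(1), no class does. Color the bad pairs from [30], using distinct colors within each class.

Fix z\* ∈ [M]. We complete the data bits to a witness for the row (z\*,g\*).

- Mark exactly the names of that row.
- For each bad pair with class κ, element u and color j, put j in A at the name (κ, z\*+u), and in B at the name (κ, z\*−u).
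- Take all sets Y⁺ and Y⁻ minimal subject to the inclusions in (Q2).

Rule (Q1) holds because keys determine rows. For the same reason, only (z\*,g\*) has all its attributes marked.

Rule (Q3) holds because a row (z\*,g) has the required parity when g is not bad, and has A ∩ B ≠ ∅ when g is bad.

For (Q2), suppose j ∈ Y⁺ ∩ Y⁻ at the name (κ,z). Let u belong to the unique bad pair of color j in class κ. Then some u′, u″ ∈ S satisfy

$$z+u'=z^*+u,\qquad z-u''=z^*-u .$$

Hence u′ + u″ = 2u. Since S is progression-free, u′ = u″ = u. So z = z\*, which is marked.

Every row (z\*,g\*) thus has a witness. By Lemma 8(b), all its constraints are essential, so every equivalent subinstance retains them. The algorithm accepts with probability 1 − o(1).

This contradicts R3SAT and proves Theorem 3(b). ∎
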